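\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pp}{\partial}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Instability of vortex rings for the 3-dimensional incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vortex ring travelling through a nearly ideal fluid is seen to develop waves along its circumference and then to break up. Widnall, Bliss and Tsai (1974) attributed this to the strain that the ring exerts on its own core. We prove that this mechanism makes smooth vortex rings of the 3d Euler equations unstable. If the streamlines of the core are closed, and are not circular at its center, then there is an unstable eigenvalue for every large azimuthal wave number, and the ring is nonlinearly unstable in the energy norm modulo rigid motions. Thin rings with an arbitrary smooth profile satisfy these conditions.
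\end{abstract}

\maketitle

\section{Introduction}

The velocity of an ideal incompressible fluid filling $\R^3$ obeys the Euler equations
\begin{equation}\label{euler}
{\bf u}_t+({\bf u}\cdot\nabla){\bf u}=-\nabla p,\qquad \operatorname{div}{\bf u}=0 .
\end{equation}
With the bracket $[v,w]=(v\cdot\nabla)w-(w\cdot\nabla)v$, the vorticity $\vec\omega=\curl{\bf u}$ satisfies
\[
\vec\omega_t+[{\bf u},\vec\omega]=0,\qquad {\bf u}=\curl(-\Delta)^{-1}\vec\omega .
\]
We use cylindrical coordinates $(r,\theta,z)$ and write $x=(r,z)$ for a point of the half-plane $\Sigma=\{r>0\}$. The rotation of this plane by $\pi/2$ is denoted by $J$.

A {\bf vortex ring} is a solution of \eqref{euler} of the form $V(\,\cdot-ct\,{\bf e}_z)$, where
\[
V=\curl(-\Delta)^{-1}\bar\omega,\qquad \bar\omega=rW(x)\,{\bf e}_\theta,\qquad W\in C_c^\infty(\Sigma).
\]
In the frame that moves with the ring, the velocity $U=V-c\,{\bf e}_z$ is steady. It has the form $U=r^{-1}J\nabla\psi$, where
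\begin{equation}\label{ring}
-\Big(\pp_r^2-\frac1r\pp_r+\pp_z^2\Big)\psi=r^2W,\qquad J\nabla\psi\cdot\nabla W=0\qquad\text{in }\Sigma .
\end{equation}
These solutions go back to Helmholtz, and thin ones were constructed by Fraenkel \cite{Fr}.

We say that a ring has a {\em regular core} if the support of $W$ lies in the interior of a smooth closed disk $D\subset\Sigma$ with the following properties: $\pp D$ is a level curve of $\psi$, and $\psi$ has exactly one critical point $x_*$ in $D$, which is a non-degenerate maximum. We call the core {\em elliptical} if, in addition, $D^2\psi(x_*)$ is not a multiple of the identity.

Within the axisymmetric class, many rings are orbitally stable \cite{Ch,CQZZ}. Experiments show a different picture once the symmetry is allowed to break: the ring develops a wave along its circumference, which grows until the ring is destroyed. The explanation proposed in \cite{WBT,WT} is known as the {\em Widnall instability}. The aim of this paper is to prove that it occurs for the Euler equations. The relevant linearized operator is
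\begin{equation}\label{L}
L\omega=-[U,\omega]+[\bar\omega,u],\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}

\subsection*{Short waves in an elliptical core}
We first describe the mechanism formally. After a dilation and a translation we may assume that $x_*=(1,0)$. In suitably rotated axes of the $x$-plane we have $-D^2\psi(x_*)=S=\operatorname{diag}(s_1,s_2)$, with $s_1,s_2>0$. Then
\[
U\approx A_*(x-x_*),\quad A_*=-JS,\qquad W(x_*)=s_1+s_2 .
\]
Consider a vorticity wave with azimuthal number $n\gg1$, whose $(r,z)$-part near $x_*$ is
\[
\xi(t)\,e^{in(\theta+k(t)\cdot(x-x_*))}.
\]
At main order, the equation $\omega_t=L\omega$ becomes
\begin{equation}\label{ode}
\dot k=-A_*^Tk,\qquad \dot\xi=A_*\xi+(s_1+s_2)\Big(I-\frac{kk^T}{1+|k|^2}\Big)J\xi .
\end{equation}
The wave vector describes the ellipses
\begin{equation}\label{kk}
k_\kappa(t)=\kappa\big(\sqrt{s_1}\cos\nu t,\,-\sqrt{s_2}\sin\nu t\big),\qquad \nu=\sqrt{s_1s_2},\quad\kappa>0 .
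\end{equation}
So $\xi$ solves a periodic system, which has a parametric resonance when $s_1\ne s_2$ \cite{Pi,Ba,Wa}.

This computation does not produce an eigenfunction. For fixed $n$, a wave packet leaves the region where \eqref{ode} is valid, and its growth might be transient. Our main result shows that the growth rates of \eqref{ode} are limits of true eigenvalues, and that the instability reaches a size independent of the initial perturbation. For a rigid motion $g$ of $\R^3$ we write $g_*V$ for the image of the field $V$.

\begin{theorem}\label{teo1}
Let $V$ be a vortex ring with a regular, elliptical core.

{\rm(a)} There is $\sigma_*>0$ with the following property. For each $\la_0\in(0,\sigma_*]$ and all large integers $n$, the operator $L$ has an eigenvalue $\la_n$, and $\la_n\to\la_0$ as $n\to\infty$. The eigenfunction is smooth, compactly supported and divergence free, and has azimuthal wave number $n$.

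{\rm(b)} There are numbers $\sigma,\eta_0,\eta_1>0$ and a divergence-free field $v\in\bigcap_sH^s(\R^3)$, with compactly supported curl, such that the following holds. For every $\delta\in(0,\eta_0)$, the solution ${\bf u}_\delta$ of \eqref{euler} with initial velocity $V+\delta v$ is smooth up to the time $T_\delta=\sigma^{-1}\log(\eta_0/\delta)$, and
\[
\inf_g\|{\bf u}_\delta(T_\delta)-g_*V\|_{L^2(\R^3)}\ \ge\ \eta_1 ,
\]
where the infimum is taken over all rigid motions.
\end{theorem}

No smallness is assumed in Theorem \ref{teo1}. Its hypotheses hold for thin rings, whatever their profile. To state this, let $f\in C^\infty(\R)$ vanish on $(-\infty,0]$ and be positive on $(0,\infty)$. Let $\psi_0$ be any radial solution of
\[
-\Delta\psi_0=f(\psi_0)\quad\text{in }\R^2,\qquad \psi_0(0)>0,
\]
and put $m=\int_{\R^2}f(\psi_0)$.

\begin{theorem}\label{teo2}
For every small $\ve>0$ there is a vortex ring with speed $c=\frac m{4\pi}|\log\ve|+O(1)$ and a regular core $D$ of diameter $O(\ve)$, centered at $x_*=(1,0)$, in which
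\[
W=\ve^{-2}f(\psi),\qquad \psi(x_*+\ve y)=\psi_0(y)+O(\ve).
\]
It satisfies
\[
(\pp_r^2-\pp_z^2)\psi(x_*)=C_0|\log\ve|+O(1)
\]
for a constant $C_0\neq0$. In particular its core is elliptical, and the conclusions of Theorem \ref{teo1} hold for it.
\end{theorem}

To our knowledge, this is the first proof of the Widnall instability, either as an eigenvalue or for the nonlinear equations. Some comments on the result and on earlier work are in order.

\medskip
$\cdot$ The resonance of a strained vortex was analyzed by formal expansions in \cite{WBT,MS,WT}, and a second resonance, caused by curvature, in \cite{FH}. The local form \eqref{ode} is the elliptical instability of Pierrehumbert \cite{Pi} and Bayly \cite{Ba}. Its reduction to an equation of Ince type is due to Waleffe \cite{Wa}.

\medskip
$\cdot$ The closest rigorous results are the short-wave criteria of Friedlander and Vishik \cite{FV} and of Lifschitz and Hameiri \cite{LH1}, which were applied to rings in \cite{LH2}; see also \cite{Vi}. They bound the essential spectral radius of the linearized evolution from below, by means of data whose frequency tends to infinity. They give neither an eigenfunction nor a departure of fixed size in $L^2$. The general theorems of \cite{FSV,LZ} on nonlinear instability assume a spectral gap, which is not known for rings.

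\medskip
$\cdot$ Unstable eigenvalues are known for columns with axial flow \cite{AO}, and for a forced ring whose cross-section is an unstable planar vortex \cite{ABC}. In Theorem \ref{teo2} the instability is not inherited from the cross-section. Indeed, a large class of straight columns with decreasing vorticity is spectrally stable in three dimensions \cite{GSm}.

\medskip
$\cdot$ The recent theory of thin rings, including leapfrogging \cite{DPMW,DHLM,GHH}, vanishing viscosity \cite{GSv} and the global motion of one ring \cite{GJZ}, is set in the axisymmetric class. Theorem \ref{teo2} shows that, without this symmetry, not even a single thin ring is orbitally stable. The stability question is mentioned in \cite{DPMW} as a difficult one, but is not studied there.

\medskip
$\cdot$ The proof of Theorem \ref{teo2} uses the inner--outer scheme of D\'avila, del Pino, Musso and Wei \cite{DPMW}. They study a ring in the stretched variable of its core, where the outer Green's function produces errors that are removed one Fourier mode at a time. Their first inner improvement removes a term of mode $2$ and size $\ve^2|\log\ve|$. We follow their scheme to that order and keep the resulting deformation, since it is what drives the instability. For the perturbation, we find an inner approximate solution, prove a-priori estimates by integrating along the closed streamlines, and correct it to an exact solution.

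\medskip
$\cdot$ Three further ideas are borrowed. The use of a periodic flow to reduce to a monodromy operator is in the spirit of Weinstein \cite{We}. The passage from approximate to true eigenvalues by the maximum principle comes from scattering theory \cite{SV,TZ}. The nonlinear step is the method of Grenier \cite{Gr}, with a nearly maximal growth rate as in \cite{DG}. The new ingredient is Proposition \ref{apriori}, which makes the maximum principle applicable to the Euler operator.

\medskip
$\cdot$ We do not treat rings with swirl, rings with discontinuous vorticity such as Hill's, or cores that are exactly circular at their center. We also do not estimate how large $n$ must be in Theorem \ref{teo1}.

\section{Scheme of the proof and organization of the paper}

\subsection*{The shape of a thin ring}
In Section \ref{sthin} we prove Theorem \ref{teo2}. In the variable $y=(x-x_*)/\ve$, the first correction to $\psi_0$ has size $\ve$. It is odd, so it does not change the Hessian at the center. The next correction has size $\ve^2|\log\ve|$ and is a pure mode $2$, forced by the logarithmic part of the Green's function.

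\subsection*{Construction of an approximate eigenfunction}
Section \ref{slin} describes $L$ on fields of azimuthal wave number $n$. The $(r,z)$-components satisfy a closed system, which is semiclassical with parameter $h=1/n$. In Section \ref{sapp} we find a growing solution of \eqref{ode} with a real exponent $\la_0$. From it we build a field $\omega$, concentrated at $x_*$, with $\|(\la_0-L)\omega\|\le Cn^{-a}\|\omega\|$ for some $a>0$.

\subsection*{Solving the full problem}
The operator $L$ is far from normal, so an approximate eigenfunction does not by itself imply the presence of spectrum. The key fact is proved in Section \ref{sest}. After division by the angular velocity, the transport part of $L$ generates a rigid rotation. The symbol of the resulting monodromy operator is a scalar multiple of a matrix in $SL_2(\R)$, whose eigenvalues are real or of modulus one. As a consequence, near $\la_0$ the resolvent can be large only very close to the real axis.

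In Section \ref{seig} the maximum principle turns this into the existence of eigenvalues. Section \ref{snon} treats the nonlinear problem.

\section{Thin travelling vortex rings}\label{sthin}

This section contains the proof of Theorem \ref{teo2}. The function $-\rho\psi_0'(\rho)$, $\rho=|y|$, is positive and nondecreasing. Hence $\psi_0$ decreases to $-\infty$ and has a single zero $\rho_0$. Also $\psi_0''(0)<0$. We put $R=\rho_0+1$ and $\ell=|\log\ve|$.

\subsection{The inner equation}
The stream function of a ring is
\[
\psi(x)=\frac1{2\pi}\int_\Sigma\sqrt{rr'}\,F\Big(\frac{|x-x'|^2}{rr'}\Big)r'W(x')\,dx'-\frac c2r^2-\mu ,
\]
where $\mu$ is a constant and
\[
F(s)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2(1-\cos\theta)+s}} .
\]
It is classical that $F(s)=F_1(s)\log(1/\sqrt s)+F_2(s)$ near $s=0$, with $F_1,F_2$ analytic and $F_1(s)=1+\frac3{16}s+O(s^2)$; see \cite{Fr,GSv}. In terms of $X=x-(1,0)$ and $X'=x'-(1,0)$, the kernel acting on $W$ is therefore
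\[
\frac1{2\pi}\Big({\sf a}(X,X')\log\frac1{|X-X'|}+{\sf b}(X,X')\Big),
\]
where ${\sf a},{\sf b}$ are analytic near $(0,0)$ and
\begin{equation}\label{aexp}
{\sf a}(X,0)=1+\frac{X_1}2-\frac{X_1^2}8+\frac3{16}|X|^2+O(|X|^3).
\end{equation}

Let $\mathcal B$ be the space of functions in $C^{2,1/2}(\bar B_R)$ that are even in $y_2$. We look for $\phi(y)=\psi((1,0)+\ve y)$ in $\mathcal B$, close to $\psi_0$, with
\begin{equation}\label{side}
\phi(0)=\psi_0(0),\qquad \pp_1\phi(0)=0 .
\end{equation}
We take $W=\ve^{-2}f(\phi(y))$ for $|y|<R$, and $W=0$ elsewhere. For such $\phi$, the function $f(\phi)$ is supported in $B_{R-1/2}$. Define
\begin{align*}
G_\ve g(y)&=\frac1{2\pi}\int\Big({\sf a}(\ve y,\ve y')\log\frac1{|y-y'|}+{\sf b}(\ve y,\ve y')\Big)g(y')\,dy',\\
H_\phi(X)&=\frac1{2\pi}\int{\sf a}(X,\ve y')f(\phi(y'))\,dy' .
\end{align*}
The equation to be solved is $\phi=G_\ve f(\phi)+\ell H_\phi(\ve y)-\frac c2(1+\ve y_1)^2-\mu$. We write
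\begin{equation}\label{speed}
c=\ell\,\pp_1H_\phi(0)+\tilde c/\ve
\end{equation}
and collect all constants in a new unknown $\tilde\mu$. This gives
\begin{equation}\label{inner}
\phi-G_\ve f(\phi)+\tilde c\Big(y_1+\frac\ve2y_1^2\Big)+\tilde\mu=\ell\,\mathcal H_\ve(\phi),
\end{equation}
where
\[
\mathcal H_\ve(\phi)=H_\phi(\ve y)-H_\phi(0)-\pp_1H_\phi(0)\Big(\ve y_1+\frac{\ve^2}2y_1^2\Big).
\]
Since $H_\phi$ is even in $X_2$, the map $\mathcal H_\ve$ and its derivative in $\phi$ are $O(\ve^2)$. More precisely, \eqref{aexp} gives
\begin{equation}\label{Q}
\mathcal H_\ve(\phi)=\ve^2Q+O\big(\ve^3+\ve^2\|\phi-\psi_0\|_{\mathcal B}\big),\qquad Q(y)=\frac{3m}{32\pi}(y_2^2-y_1^2).
\end{equation}
By the Schauder estimates, $G_\ve=G_0+\ve G_1+O(\ve^2)$ as operators from $C^{1/2}$ functions supported in $B_{R-1/2}$ into $C^{2,1/2}(\bar B_R)$. Up to a constant, $G_0g$ is the logarithmic potential of $g$. The kernel of $G_1$ changes sign under $(y,y')\mapsto(-y,-y')$, so $G_1f(\psi_0)$ is odd.

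At $\ve=0$, equation \eqref{inner} has a solution $(\psi_0,0,\mu_0)$, because $\psi_0-G_0f(\psi_0)$ is radial and harmonic. The linearized operator there is
\[
\mathcal A(\varphi,\tilde c,\tilde\mu)=\varphi-G_0\big(f'(\psi_0)\varphi\big)+\tilde cy_1+\tilde\mu .
\]

\begin{lemma}\label{iso}
The operator $\mathcal A$ is an isomorphism from $\{\varphi\in\mathcal B:\varphi(0)=\pp_1\varphi(0)=0\}\times\R^2$ onto $\mathcal B$.
\end{lemma}

\begin{proof}
It is a compact perturbation of the isomorphism $(\varphi,\tilde c,\tilde\mu)\mapsto\varphi+\tilde cy_1+\tilde\mu$, so it suffices to prove injectivity. If $\mathcal A(\varphi,\tilde c,\tilde\mu)=0$, this equation extends $\varphi$ to a solution of $\Delta\varphi+f'(\psi_0)\varphi=0$ in $\R^2$. Write $\varphi=\sum_{j\ge0}\varphi_j(\rho)\cos j\vartheta$ in polar coordinates.

The regular solutions of the equation for mode $j$ form a line, and the nonzero ones behave like a nonzero multiple of $\rho^j$ at the origin. The conditions at $y=0$ thus give $\varphi_0=\varphi_1=0$.

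For $j\ge2$ we have $\varphi_j=O(\rho^{-j})$ at infinity. The function $Z=-\psi_0'>0$ solves the equation for mode $1$, and it is comparable to $\rho$ at the origin and to $1/\rho$ at infinity. The quotient $g=\varphi_j/Z$ satisfies
\[
(\rho Z^2g')'=(j^2-1)Z^2g/\rho .
\]
Multiplying by $g$ and integrating over $(0,\infty)$ gives $g=0$. Hence $\varphi=0$, and then $\tilde c=\tilde\mu=0$.
\end{proof}

\subsection{Improvement of the approximation}
Define two corrections by
\[
\mathcal A(\phi_1,c_1,\mu_1)=G_1f(\psi_0),\qquad \mathcal A(\phi_2,c_2,\mu_2)=Q .
\]
By \eqref{Q}, the triple $(\psi_0,0,\mu_0)+\ve(\phi_1,c_1,\mu_1)+\ve^2\ell(\phi_2,c_2,\mu_2)$ solves \eqref{inner} up to an error $O(\ve^2)$. Lemma \ref{iso} and the contraction principle give an exact solution of \eqref{side} and \eqref{inner} with
\begin{equation}\label{exp}
\phi=\psi_0+\ve\phi_1+\ve^2\ell\,\phi_2+O(\ve^2)\quad\text{in }\mathcal B,\qquad \tilde c=O(\ve).
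\end{equation}
It is smooth by elliptic regularity, and it defines a solution of \eqref{ring}. The formula for $c$ follows from \eqref{aexp} and \eqref{speed}.

Since $\phi$ is close to $\psi_0$ in $C^2$, its only critical point is a non-degenerate maximum at $y=0$. So the set $\{\phi\ge\psi_0(R-1/4)\}$ is a regular core.

The operator $\mathcal A$ preserves Fourier modes. Thus $\phi_1$ is odd and $D^2\phi_1(0)=0$. Likewise $\phi_2=g(\rho)\cos2\vartheta$, and $g\not\equiv0$ because $Q\not\equiv0$. As $Q$ is harmonic, $\Delta\phi_2+f'(\psi_0)\phi_2=0$. Therefore $g=C_2\rho^2+O(\rho^4)$ with $C_2\ne0$. From \eqref{exp} we obtain
\[
(\pp_r^2-\pp_z^2)\psi(x_*)=\ve^{-2}(\pp_1^2-\pp_2^2)\phi(0)=4C_2\,\ell+O(1).
\]
This proves Theorem \ref{teo2}.\qed

\section{The linearized operator}\label{slin}

From now on we fix a ring with a regular, elliptical core and $x_*=(1,0)$. Constants may depend on the ring. They do not depend on $n$ unless this is indicated.

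The planar field $U$ is Hamiltonian for the area form $r\,dr\,dz$. By the isochore Morse lemma \cite{CV} near $x_*$, and action--angle variables away from it, there is a diffeomorphism $x\mapsto y$ from $D$ onto the closed unit disk such that
\begin{equation}\label{aa}
U\cdot\nabla=\varpi(y)\,\pp_\vartheta .
\end{equation}
Here $\vartheta$ is the polar angle of $y$, and $\varpi$ is smooth, radial and positive. We fix a smaller disk $D_0=\{|y|\le\rho_1\}$, $\rho_1<1$, whose interior contains the support of $W$. Its interior contains $x_*$ as well.

For $n\in\Z$ and integer $s\ge0$, let $X_n^s$ be the space of complex divergence-free fields in $H^s(\R^3)$ of the form
\[
\omega=e^{in\theta}\big(\omega^m(x)+\omega^\theta(x){\bf e}_\theta\big),\qquad \omega^m=\omega^r{\bf e}_r+\omega^z{\bf e}_z,
\]
which vanish for $x\notin D_0$. We write $X_n=X_n^0$, and $\|\cdot\|$ for $L^2$ norms. For $n\neq0$ the divergence condition reads
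\begin{equation}\label{div}
\omega^\theta=\frac in\nabla\cdot(r\omega^m).
\end{equation}

We split $L=T+K$, with $T\omega=-[U,\omega]$ and $K\omega=[\bar\omega,u]$. If $A=\nabla U$ is the $2\times2$ Jacobian matrix of $U$ in $\Sigma$, then
\begin{equation}\label{T}
(T\omega)^m=-U\cdot\nabla\omega^m+A\omega^m,\qquad (T\omega)^\theta=-r\,U\cdot\nabla(\omega^\theta/r).
\end{equation}
Since $\bar\omega=W\,r{\bf e}_\theta$ and $[r{\bf e}_\theta,u]=inu$, we have
\begin{equation}\label{K}
K\omega=inWu-(u\cdot\nabla W)\,r{\bf e}_\theta .
\end{equation}
Moreover $\curl(\omega\times r{\bf e}_\theta)=[r{\bf e}_\theta,\omega]=in\omega$. Denoting the Leray projection by $\PP$, we deduce that
\begin{equation}\label{u}
inu=\PP\big(e^{in\theta}rJ\omega^m\big).
\end{equation}
The $(r,z)$-components thus satisfy a closed system:
\begin{equation}\label{closed}
\big((\la-L)\omega\big)^m=(\la+U\cdot\nabla-A-B_n)\,\omega^m,\qquad B_nY=W\big(\PP(e^{in\theta}rJY)\big)^m .
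\end{equation}

\begin{lemma}\label{basic}
{\rm(a)} The group $e^{tT}$ grows at most polynomially on each $X_n^s$. On $X_n$ the bound is uniform in $n$.

{\rm(b)} $K$ is bounded from $X_n^s$ to $X_n^{s+1}$. For $n\ge1$,
\[
\|K\omega\|\le C\|\omega^m\|,\qquad \|K\omega\|_{H^1(D)}\le Cn\|\omega\| .
\]

{\rm(c)} The spectrum of $L$ on $X_n$ in $\{\Re\la>0\}$ consists of isolated eigenvalues with smooth eigenfunctions. If $\Lambda\ge0$ bounds their real parts and $\Lambda'>\Lambda$, then
\[
\|e^{tL}\|_{X_n^s\to X_n^s}\le C(n,s,\Lambda')\,e^{\Lambda't}\qquad\text{for }t\ge0 .
\]
\end{lemma}

\begin{proof}
The group $e^{tT}$ is the push-forward by the flow of $U$. By \eqref{aa}, all derivatives of this flow grow polynomially on $D$. The formulas \eqref{T} do not involve $n$. This gives (a).

Part (b) follows from \eqref{K}, \eqref{u} and the estimate $\|u\|_{H^{s+1}}\le C_s\|\omega\|_{H^s}$.

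By (b), $K$ is compact on $X_n^s$. Hence $e^{tL}-e^{tT}$ is compact, and the essential growth bound of $e^{tL}$ is at most $0$. For any $C_0$-semigroup, the spectrum of the generator to the right of the essential growth bound consists of isolated eigenvalues, and the growth bound is the maximum of the essential growth bound and the spectral bound \cite[Corollary IV.2.11]{EN}. Finally, an eigenfunction with $\Re\la>0$ satisfies $\omega=(\la-T)^{-1}K\omega$, so it belongs to every $X_n^s$.
\end{proof}

Let $n\ge1$ and $h=1/n$. We write $\Op(b)=b(x,-ih\nabla)$, and $H^s_h$ for the Sobolev space with derivatives $h\nabla$. We use the following facts from \cite[Chapters 4 and 9]{Zw}.

If all derivatives of $b$ and $b'$ are bounded, then $\Op(b)$ is bounded on $L^2$ and
\[
\Op(b)\Op(b')=\Op(bb')+O(h).
\]
The constants are controlled by finitely many of these derivatives. For symbols with $|\pp_x^\alpha\pp_k^\beta b|\le C_{\alpha\beta}(1+|k|)^{j-|\beta|}$, the same calculus holds between the spaces $H_h^s$. For such symbols with compact support in $x$, a change of variables acts on the symbol by the cotangent map, up to an error $O(h)$.

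\begin{lemma}\label{symbol}
For $s=0,1$ and $Y$ supported in $D$,
\[
\|B_nY-\Op(b)Y\|_{H_h^s}\le Ch\|Y\|_{H^s_h},\qquad b(x,k)=rW\Big(I-\frac{kk^T}{|k|^2+r^{-2}}\Big)J .
\]
The matrix $b$ is real and has zero trace.
\end{lemma}

\begin{proof}
Put $Y'=rJY$ and $\Delta_n=\pp_r^2+r^{-1}\pp_r+\pp_z^2-n^2r^{-2}$. The $(r,z)$-part of $\PP(e^{in\theta}Y')$ is $Y'-h\nabla P$, where $P$ is the finite-energy solution of
\[
-h^2\Delta_nP=-hr^{-1}\nabla\cdot(rY').
\]
Take $\chi_1\in C_c^\infty(\Sigma)$ equal to $1$ near $D$, and set
\[
\tilde P=\Op\Big(\frac{-i\chi_1k^T}{|k|^2+r^{-2}}\Big)Y'.
\]
By the symbolic calculus, $h^2\Delta_n(P-\tilde P)$ is supported in the support of $\chi_1$, and its norm in $H_h^{s-1}$ is at most $Ch\|Y\|_{H_h^s}$. Testing against $P-\tilde P$ gives
\[
\int_\Sigma\Big(|h\nabla(P-\tilde P)|^2+r^{-2}|P-\tilde P|^2\Big)\,r\,dx\le Ch^2\|Y\|^2 .
\]
For $s=1$, interior regularity then bounds $P-\tilde P$ in $H^2_h(D)$ by $Ch\|Y\|_{H^1_h}$. Replacing $P$ by $\tilde P$ in $B_nY=W(Y'-h\nabla P)$ gives the estimate. The trace of $b$ vanishes because $b$ is a symmetric matrix times $J$.
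\end{proof}

\section{An approximate eigenfunction}\label{sapp}

\subsection{The inner problem}
We first solve \eqref{ode}, for an arbitrary nonzero ellipticity.

\begin{lemma}\label{hill}
There is $\sigma_*>0$ with the following property. For each $\la_0\in(0,\sigma_*]$ there is $\kappa_0>0$ such that \eqref{ode}, with $k=k_{\kappa_0}$, has a solution $\xi=e^{\la_0t}\,\Xi(t)$, where $\Xi\not\equiv0$ has period $2\pi/\nu$.
\end{lemma}

\begin{proof}
Since $JS+SJ=(s_1+s_2)J$, the system \eqref{ode} can be written as
\[
\dot k=-SJk,\qquad \dot\xi=SJ\xi-\frac{(s_1+s_2)\,w}{1+|k|^2}\,k,\qquad w:=k\cdot J\xi .
\]
The matrix $JSJ$ is symmetric and $JSJk=-J\dot k$. This gives $\dot w=2\dot k\cdot J\xi$. Using also $\ddot k=-\nu^2k$ and $\dot k\cdot Jk=-\nu^2\kappa^2$, we find
\[
\ddot w=-4\nu^2w+\frac{2(s_1+s_2)\nu^2\kappa^2}{1+|k|^2}\,w .
\]
The vectors $k$ and $\dot k$ are independent, so $\xi\mapsto(w,\dot w)$ is a $2\pi/\nu$-periodic change of unknowns. Set
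\[
\tau=\nu t,\qquad {\sf e}=\frac{s_1-s_2}{s_1+s_2},\qquad p=\frac{\kappa^2(s_1+s_2)}{2+\kappa^2(s_1+s_2)} .
\]
Then $0<|{\sf e}|<1$, the parameter $p$ ranges over $(0,1)$, and
\begin{equation}\label{ince}
w''+q_p(\tau)w=0,\qquad q_p(\tau)=4-\frac{4p}{1+{\sf e}p\cos2\tau}.
\end{equation}

For $p\in[0,1]$ consider the operator $-d^2/d\tau^2-q_p$ on $(0,\pi/2)$. Let $E_1(p)$ be its lowest eigenvalue with the conditions $w'(0)=w(\pi/2)=0$, and $E_2(p)$ the lowest with $w(0)=w'(\pi/2)=0$. The function $q_p$ is even and $\pi$-periodic. By Floquet theory \cite[Chapters 1--3]{Ea}, $E_1$ and $E_2$ are the two lowest antiperiodic eigenvalues, and the trace of the monodromy over $[0,\pi]$ is less than $-2$ strictly between them.

We claim that $E_1(p)\ne E_2(p)$ for $p>0$. Otherwise, let $E$ be the common value and $w_1,w_2$ the positive eigenfunctions. Then
\[
\big(w_1'w_2'+(q_p+E)w_1w_2\big)'=q_p'\,w_1w_2 .
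\]
The expression in parentheses vanishes at both endpoints, whereas $q_p'$ has a strict sign on $(0,\pi/2)$. This is a contradiction.

At $p=0$ we have $E_1=E_2=-3$. At $p=1$, equation \eqref{ince} has the positive periodic solution $1+{\sf e}\cos2\tau$. So $0$ is then the lowest periodic eigenvalue, and $E_1,E_2>0$. By continuity, $E_1(p_*)+E_2(p_*)=0$ for some $p_*\in(0,1)$. By the claim, $0$ lies strictly between these two numbers.

The trace of the monodromy of \eqref{ince} at $p_*$ is therefore $-2\cosh(\pi\sigma_*/\nu)$ for some $\sigma_*>0$. At $p=0$ the trace is $2$. Given $\la_0\in(0,\sigma_*]$, it thus equals $-2\cosh(\pi\la_0/\nu)$ at some $p\in(0,p_*]$. For this $p$, the multiplier over the time $2\pi/\nu$ is $e^{2\pi\la_0/\nu}$, as required.
\end{proof}

\subsection{The error of approximation}

\begin{prop}\label{quasi}
Let $\la_0\in(0,\sigma_*]$. There is $a>0$ such that, for all large $n$, some smooth nonzero $\omega\in X_n$ satisfies
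\[
\|(\la_0-L)\omega\|\le Cn^{-a}\|\omega\| .
\]
\end{prop}

\begin{proof}
The pair $(\kappa,t)$ in \eqref{kk} is a system of coordinates on $\R^2\setminus\{0\}$. Fix a nonzero $\beta\in C_c^\infty(-1,1)$. For small $\gamma>0$, define a Schwartz field $G(X)$ by its Fourier transform
\[
\hat G(k_\kappa(t))=\gamma^{-1/2}\beta\Big(\frac{\kappa-\kappa_0}\gamma\Big)\,\Xi(t).
\]
Then $\|G\|$ is bounded above and below. The support of $\hat G$ lies in a fixed annulus, and each Schwartz seminorm of $G$ is bounded by a power of $1/\gamma$.

Consider the frozen operator
\[
L_*G=\la_0G+A_*X\cdot\nabla G-A_*G-b(x_*,-i\nabla)G .
\]
Since $\tr A_*=0$, the Fourier transform turns $A_*X\cdot\nabla$ into $-A_*^Tk\cdot\nabla_k$, which is $\pp_t$ in these coordinates. By Lemma \ref{hill}, the transform of $L_*G$ at $k_\kappa(t)$ equals
\[
\big(b(x_*,k_{\kappa_0}(t))-b(x_*,k_\kappa(t))\big)\,\hat G(k_\kappa(t)).
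\]
Therefore $\|L_*G\|_{H^1}\le C\gamma$.

Let $\chi_0\in C_c^\infty(D_0)$ equal $1$ near $x_*$. We set
\[
\omega^m(x)=\chi_0(x)\,h^{-1}G(X),\qquad X=\frac{x-x_*}h,
\]
and define $\omega^\theta$ by \eqref{div}. We compare \eqref{closed} with $L_*$, using Lemma \ref{symbol}. In the variable $X$, the operator $U\cdot\nabla$ differs from $A_*X\cdot\nabla_X$ by a vector field of size $O(h|X|^2)$. The coefficients $A$ and $b$ differ from their values at $x_*$ by $hX$ times a bounded symbol. The cut-off acts only where $|X|\ge C^{-1}h^{-1}$. Each of these errors is bounded in $H^1_h$ by $h$ times a Schwartz seminorm of $G$. Hence, for some $M$,
\[
\big\|\big((\la_0-L)\omega\big)^m\big\|_{H^1_h}\le C\big(\gamma+h\gamma^{-M}\big).
\]
The field $(\la_0-L)\omega$ is divergence free, so by \eqref{div} its whole $L^2$ norm obeys the same bound. We choose $\gamma=h^{1/(M+1)}$. Then $\|\omega\|$ is bounded below for large $n$, and the proposition follows.
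\end{proof}

\section{An a-priori estimate}\label{sest}

We extend $\varpi$ to a smooth, positive, radial function on $\R^2$, constant for large $|y|$. Given $\la_0>0$, we put $b_0=\min\{1,\frac14\min\varpi\}$ and
\[
\mathcal S=\{\la:\ \la_0/2\le\Re\la\le2\la_0,\ |\Im\la|\le b_0\}.
\]

\begin{prop}\label{apriori}
There are constants $C$ and $M$ with the following property. If $\la\in\mathcal S$ and $|\Im\la|^M\ge Ch$, then $\la-L$ is invertible on $X_n$, and
\[
\|(\la-L)^{-1}\|\le C\,|\Im\la|^{-M}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{basic}(c), it suffices to bound $\|\omega\|$ in terms of $\|g\|$ when $\omega$ is in the domain of $L$ and $(\la-L)\omega=g$.

\medskip
{\em Step 1. Reduction to a rotation.} We regard $\omega^m$ as a $\mathbb C^2$-valued function of $y\in\R^2$, supported in $D_0$. Let $\chi(y)$ be a radial cut-off, equal to $1$ on $D_0$ and supported in $\{|y|<1\}$. By \eqref{aa} and \eqref{closed},
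\begin{equation}\label{rot}
(\pp_\vartheta+\mathcal C)\,\omega^m=\frac{g^m}\varpi,\qquad \mathcal C=\frac{\la-\chi A-B_n\chi}\varpi .
\end{equation}
By Lemma \ref{symbol} and the change of variables formula, on $L^2(\R^2)$ we have
\[
\mathcal C=\Op\Big(\frac\la\varpi-d\Big)+O(h),\qquad d(y,\eta)=\frac{\chi A+\tilde b(y,\eta)}\varpi .
\]
Here $\tilde b$ is the symbol $b$ written in the new coordinates. It is real and has zero trace, and all derivatives of $d$ are bounded.

Let $\rho_t$ be the rotation by the angle $t$, acting on both $y$ and $\eta$. The planar divergence of $U$ is $\tr A=-U^r/r=-\varpi\,\pp_\vartheta\log r$. Since $\chi$ is radial, it follows that
\begin{equation}\label{trace}
\int_0^{2\pi}\tr d\circ\rho_t\,dt=0 .
\end{equation}

\medskip
{\em Step 2. The monodromy operator.} The operator $\mathcal C$ is bounded uniformly in $n$ and $\la\in\mathcal S$. Hence so is the group $\mathcal U(t)=e^{-t(\pp_\vartheta+\mathcal C)}$, for $0\le t\le2\pi$. Equation \eqref{rot} gives
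\begin{equation}\label{mono}
\big(I-\mathcal U(2\pi)\big)\omega^m=\int_0^{2\pi}\mathcal U(t)\,\frac{g^m}\varpi\,dt .
\end{equation}
Put $\mathcal V(t)=e^{t\pp_\vartheta}\mathcal U(t)$. Then $\mathcal V(2\pi)=\mathcal U(2\pi)$. Conjugation by a rotation acts exactly on symbols, so
\[
\mathcal V'(t)=\Big(\Op\Big(d\circ\rho_t-\frac\la\varpi\Big)+O(h)\Big)\mathcal V(t),\qquad \mathcal V(0)=I .
\]
Let $\mathsf M_t(y,\eta)$ solve $\pp_t\mathsf M_t=(d\circ\rho_t)\mathsf M_t$, with $\mathsf M_0=I$. All derivatives of $\mathsf M_t$ are bounded for $0\le t\le 2\pi$. By the composition formula, $\Op(e^{-\la t/\varpi}\mathsf M_t)$ satisfies the equation for $\mathcal V$ up to $O(h)$. Duhamel's formula then yields
\[
\mathcal U(2\pi)=\Op(\mathsf m)+O(h),\qquad \mathsf m=e^{-\la t_0}\mathsf M_{2\pi},\quad t_0(y)=\frac{2\pi}{\varpi(y)} .
\]

\medskip
{\em Step 3. Inversion of the symbol.} The matrix $\mathsf M_{2\pi}$ is real, and its determinant is $1$ by \eqref{trace}. So each of its eigenvalues $\mu$ is real or has modulus one. If $|\mu|=1$, then
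\[
|1-e^{-\la t_0}\mu|\ge1-e^{-\la_0t_0/2}.
\]
If $\mu$ is real, we use that $t_0|\Im\la|\le\pi/2$ to get
\[
|1-e^{-\la t_0}\mu|=\big|e^{it_0\Im\la}-e^{-t_0\Re\la}\mu\big|\ge|\sin(t_0\Im\la)|\ge\frac2\pi\,t_0|\Im\la| .
\]
In both cases $|\det(I-\mathsf m)|\ge C^{-1}|\Im\la|^2$, uniformly in $(y,\eta)$.

It follows that each derivative of $(I-\mathsf m)^{-1}$ is bounded by a power of $1/|\Im\la|$. Hence, for some $M$, the operator $\mathcal E=\Op((I-\mathsf m)^{-1})$ satisfies
\[
\|\mathcal E\|\le C|\Im\la|^{-M},\qquad \big\|\mathcal E\,(I-\mathcal U(2\pi))-I\big\|\le Ch\,|\Im\la|^{-M}.
\]
Under our hypothesis, with its constant chosen large, the last norm is at most $1/2$. Applying $\mathcal E$ to \eqref{mono} gives
\[
\|\omega^m\|\le C|\Im\la|^{-M}\|g\| .
\]

\medskip
{\em Step 4. The azimuthal component.} We have $\omega=(\la-T)^{-1}(g+K\omega)$. By parts (a) and (b) of Lemma \ref{basic},
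\[
\|\omega\|\le C\big(\|g\|+\|\omega^m\|\big),
\]
and the proof is complete.
\end{proof}

\section{Existence of unstable eigenvalues}\label{seig}

In this section we prove part (a) of Theorem \ref{teo1}. Fix $\la_0\in(0,\sigma_*]$ and $0<\varrho<\min\{\la_0/2,b_0\}$. It suffices to show that, for all large $n$, the operator $L$ on $X_n$ has an eigenvalue in the disk $\{|\la-\la_0|<\varrho\}$.

Assume that this fails for arbitrarily large $n$. For these $n$, Lemma \ref{basic}(c) shows that $\mathcal R(\la)=(\la-L)^{-1}$ is holomorphic in the disk. Constants in this section may depend on $\varrho$.

\begin{lemma}\label{rough}
For these $n$, when they are large, $\|\mathcal R(\la)\|\le e^{Cn^2}$ for $|\la-\la_0|\le\varrho/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(a), $\|(\la-T)^{-1}\|\le C_1$ in the disk. The embedding $H^1(D)\subset L^2(D)$ can be approximated by operators of rank $N$ with error $CN^{-1/2}$. By Lemma \ref{basic}(b) we can therefore write $K=K'+K''$ on $X_n$, where
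\[
\operatorname{rank}K'\le N\le Cn^2,\qquad \|K''\|\le\frac1{2C_1},\qquad \|K'\|\le C .
\]
The resolvent $\mathcal R''(\la)=(\la-T-K'')^{-1}$ is holomorphic in the disk and bounded by $2C_1$. With $\mathcal F(\la)=K'\mathcal R''(\la)$ we have
\[
\mathcal R=\mathcal R''(I-\mathcal F)^{-1},\qquad (I-\mathcal F)^{-1}=I+K'\mathcal R .
\]
The function $\mathcal D(\la)=\det(I-\mathcal F(\la))$ is holomorphic and has no zeros in the disk. The standard bounds for an operator of rank at most $N$ \cite[Chapter V]{GK} give
\[
|\mathcal D|\le C_2^N,\qquad \|(I-\mathcal F)^{-1}\|\le\frac{C_2^N}{|\mathcal D|},\qquad C_2=1+\sup\|\mathcal F\| .
\]
At the point $\la_1=\la_0+i\varrho/4$, Proposition \ref{apriori} gives $\|\mathcal R(\la_1)\|\le C$. Hence
\[
|\mathcal D(\la_1)|^{-1}=\big|\det\big(I+K'\mathcal R(\la_1)\big)\big|\le C^N .
\]
So the nonnegative harmonic function $\log(C_2^N/|\mathcal D|)$ is at most $CN$ at $\la_1$. By Harnack's inequality it is at most $CN$ for $|\la-\la_0|\le\varrho/2$, which proves the lemma.
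\end{proof}

Put $\delta_n=(\log n)^{-2}$. On the rectangle $|\Re\la-\la_0|\le\varrho/4$, $|\Im\la|\le\delta_n$, consider the holomorphic function
\[
\Phi(\la)=\exp\Big(-\cosh\frac{\la-\la_0}{\delta_n}\Big)\,\mathcal R(\la).
\]
For real $\alpha,\beta$ with $|\beta|\le1$ we have $\Re\cosh(\alpha+i\beta)=\cosh\alpha\cos\beta\ge\frac12\cosh\alpha$. On the horizontal sides, Proposition \ref{apriori} thus gives $\|\Phi\|\le C(\log n)^{2M}$. On the vertical sides, Lemma \ref{rough} gives
\[
\|\Phi\|\le\exp\Big(Cn^2-\frac12\cosh\frac{\varrho(\log n)^2}4\Big)\le1
\]
for large $n$. By the maximum principle,
\[
\|\mathcal R(\la_0)\|=e\,\|\Phi(\la_0)\|\le C(\log n)^{2M}.
\]
On the other hand, Proposition \ref{quasi} gives $\|\mathcal R(\la_0)\|\ge C^{-1}n^a$. This is a contradiction for large $n$. The eigenfunctions are smooth by Lemma \ref{basic}(c), and part (a) is proved.\qed

\section{The nonlinear problem and conclusion of the proof}\label{snon}

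We now prove part (b) of Theorem \ref{teo1}. We work in the moving frame, where the velocity is $U+u$ and
\begin{equation}\label{pert}
u_t+\PP(U\cdot\nabla u+u\cdot\nabla U+u\cdot\nabla u)=0 .
\end{equation}
Equivalently, $\omega=\curl u$ solves $\omega_t=L\omega+[\omega,u]$.

\subsection{An approximate solution of high order}
Let $\Lambda$ be the supremum of the real parts of the eigenvalues of $L$ on all the spaces $X_n$, $n\in\Z$. By part (a), $\Lambda>0$. The energy identity for the linear part of \eqref{pert} gives $\Lambda\le\|\nabla U\|_{L^\infty}$.

Choose an eigenvalue $\la$ with $\sigma:=\Re\la>\Lambda/2$. Let $\omega_*$ be a corresponding eigenfunction and $u_*$ its velocity, normalized so that $v:=\Re u_*\ne0$. We define $\omega_1=\Re(e^{\la t}\omega_*)$ and, for $j\ge2$,
\[
\pp_t\omega_j=L\omega_j+\sum_{i+l=j}[\omega_i,u_l],\qquad \omega_j(0)=0,
\]
where $u_l=\curl(-\Delta)^{-1}\omega_l$.

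By induction, each $\omega_j$ is smooth, divergence free and supported in the solid torus generated by $D_0$. It contains only finitely many azimuthal modes. We apply Lemma \ref{basic}(c) to each of them, with $\Lambda<\Lambda'<2\sigma$. Duhamel's formula then gives, again by induction,
\begin{equation}\label{uj}
\|u_j(t)\|_{H^s}\le C_{j,s}\,e^{j\sigma t}\qquad\text{for all }s\text{ and all }t\ge0 .
\end{equation}

Let $u^{app}=\sum_{j=1}^N\delta^ju_j$ and $\zeta(t)=\delta e^{\sigma t}$. As long as $\zeta\le1$, this field solves \eqref{pert} up to an error $\mathsf E$, and
\[
\|u^{app}\|_{H^4}\le C_N\zeta,\qquad \|\mathsf E\|_{H^3}\le C_N\zeta^{N+1}.
\]

\subsection{Estimate of the remainder}
Let $u$ solve \eqref{pert} with $u(0)=\delta v$, and put $w=u-u^{app}$, so that $w(0)=0$. While $\|u^{app}\|_{H^4}\le1$ and $\|w\|_{H^3}\le1$, the usual energy estimate gives
\[
\frac d{dt}\|w\|_{H^3}\le C_*\|w\|_{H^3}+C_N\zeta^{N+1},
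\]
where $C_*$ depends only on $U$. We fix $N\geq1$ with $(N+1)\sigma>C_*$. Gronwall's inequality then yields $\|w\|_{H^3}\le C\zeta^{N+1}$.

Let $\eta_0>0$ be small and independent of $\delta$. By continuity, both conditions hold as long as $\zeta\le\eta_0$, that is, on $[0,T_\delta]$. The solution is smooth on this interval, since its $H^3$ norm stays bounded. By \eqref{uj},
\begin{equation}\label{final}
\|u(T_\delta)-\eta_0v_\delta\|_{L^2}\le C\eta_0^2,\qquad v_\delta=\Re\big(e^{iT_\delta\Im\la}u_*\big),
\end{equation}
with $C$ independent of $\delta$ and $\eta_0$.

Let $E$ be the real span of $\Re u_*$ and $\Im u_*$. If $\la$ is real, then $v_\delta=v$. Otherwise $\Re u_*$ and $\Im u_*$ are independent. In both cases the fields $v_\delta$ stay in a fixed compact subset of $E\setminus\{0\}$.

\subsection{Conclusion of the proof of Theorem \ref{teo1}}
Let $\mathcal O=\{g_*V\}\subset L^2(\R^3)$ be the orbit of the ring under rigid motions. Since $V=O(|\cdot|^{-3})$ and $\nabla V=O(|\cdot|^{-4})$ at infinity, the map $g\mapsto g_*V$ is $C^1$. Also $g_*V\rightharpoonup0$ as $g$ tends to infinity. Hence, near $V$, the orbit is an embedded finite-dimensional $C^1$ manifold. Its tangent space $\mathcal T$ consists of the fields $[Z,V]$, where $Z$ is an infinitesimal rigid motion.

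A rigid motion maps solutions of \eqref{euler} to solutions. Differentiating in $g$, we see that $[Z(\cdot+ct\,{\bf e}_z),V]$ solves the linear part of \eqref{pert}. This solution is affine in $t$. By contrast, the linearized solution starting from a nonzero element of $E$ grows exponentially. So $E\cap\mathcal T=\{0\}$.

It follows that there is $c_0>0$, independent of $\delta$, such that
\[
\operatorname{dist}_{L^2}(V+\eta_0v_\delta,\mathcal O)\ge2c_0\eta_0
\]
for all small $\eta_0$. We fix $\eta_0$ so small that also $C\eta_0\le c_0$ in \eqref{final}. Then
\[
\operatorname{dist}_{L^2}(V+u(T_\delta),\mathcal O)\ge c_0\eta_0=:\eta_1 .
\]
The solution ${\bf u}_\delta(T_\delta)$ in the original frame is a translate of $V+u(T_\delta)$, so it lies at the same distance from $\mathcal O$. This proves Theorem \ref{teo1}.\qed

\end{document}
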